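\documentclass[11pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amsthm,amssymb,cite}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\Id}{\mathbf{I}}
\newcommand{\tr}{\operatorname{tr}}

\title{Positivity of the Source Model Secret-Key Capacity Is Undecidable and Has No Single-Letter Characterization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gohari, G\"unl\"u, and Kramer characterized the sources with positive secret-key (SK) capacity by an $n$-letter inequality. It is shown here that no computable characterization exists: deciding whether a finite source with rational probabilities has positive SK capacity is equivalent to the halting problem. Moreover, for certain fixed alphabets, the set of sources with zero SK capacity is not definable in the real exponential field. Hence no single-letter formula with auxiliary random variables of bounded cardinality gives the SK capacity, or even its zero set. The proofs combine a converse based on operators with a coding scheme that turns a derivation in a group into a key. The converse also gives a source with ternary $X$ and $Y$ for which the Gohari--Anantharam upper bound is not tight. This source disproves the characterization of zero capacity conjectured by Abin and Gohari.
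\end{abstract}

\section{Introduction}
In the source model of key agreement \cite{AC,Maurer}, a probability mass function (pmf) $p_{XYZ}$ on finite alphabets is sampled independently $n$ times. Alice receives $X^n$, Bob receives $Y^n$, and Eve receives $Z^n$. Alice and Bob may use private randomness and may exchange any number of authenticated messages, whose transcript $\mathbf F$ is given to Eve. They then output keys $K_A,K_B\in\mathcal K$. A rate $R$ is achievable if, for every $\delta>0$, some protocol satisfies
\begin{align}
\mathbb P[K_A\ne K_B]\le\delta,\qquad
\tfrac1n\log|\mathcal K|\ge R-\delta,\qquad
\tfrac1nH(K_A|Z^n\mathbf F)\ge\tfrac1n\log|\mathcal K|-\delta .
\end{align}
The largest achievable rate is the secret-key (SK) capacity $S(X;Y\|Z)$.

We study the question of when $S(X;Y\|Z)>0$. Orlitsky and Wigderson \cite{OW} and Gohari, G\"unl\"u, and Kramer \cite{GGK} gave necessary and sufficient conditions. Both conditions involve an unbounded blocklength, so neither is a decision procedure \cite[Remark 1]{GGK}. The conjecture that zero capacity is equivalent to zero intrinsic information \cite{MW} was recently disproved by Pauwels, Gisin, and Renner \cite{PGR}. Their example is consistent with a refined conjecture of Abin and Gohari \cite{AG}, which we recall in Section~\ref{sec:upper}.

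\subsection{Overview of the Main Results}
We prove that the unbounded blocklength cannot be removed from the characterization of \cite{GGK}, and that no other algorithm can replace it: positivity of the SK capacity is undecidable (Theorem~\ref{thm:undec}). We also prove, without any unproved hypothesis, that the SK capacity has no single-letter formula with bounded cardinalities (Theorem~\ref{thm:nosingle}).

Two criteria for general sources are behind these results. The first gives zero capacity when the source has a suitable model in terms of operators (Theorem~\ref{thm:converse}). The second gives positive capacity when a certain bilinear form, defined on perturbations that Eve cannot see, is not symmetric (Theorem~\ref{thm:sym}). We apply both to sources built from algebraic relations (Theorem~\ref{thm:matrix}). A representation of the relations gives an operator model. A derivation showing that the relations contradict the statistics of the source gives a code, however long the derivation is. Finally, a small explicit source separates the SK capacity from the upper bound of \cite{GA} (Theorem~\ref{thm:example}).

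Undecidability is known for network coding \cite{LiNC}, and Agarwal \cite{Agarwal} used undecidability to exclude certain finite-letter formulas for channels with memory. Our problem has one memoryless source and two legitimate terminals. The idea of encoding groups in bipartite correlations comes from Slofstra's work on quantum correlations \cite{Slofstra}; see \cite{FMS} for fixed alphabets. There the representation is itself the object being sought. Here the main work is to show that a classical key agreement protocol can detect an algebraic obstruction to a representation.

Section~\ref{sec:prelim} collects the results that we use. Section~\ref{sec:main} states the theorems and Section~\ref{sec:proofs} proves them. Two lemmas are proved in the Appendix.

\section{Preliminaries}\label{sec:prelim}
\subsection{Notation and Definitions}
Logarithms are natural and $[k]=\{1,\dots,k\}$. We write $\Id$ for an identity matrix and $E_{st}$ for a matrix unit. The inner product of a Hilbert space is $(\cdot,\cdot)$, and $vv^*$ is the operator $w\mapsto(v,w)v$. For functions $\phi$ on $\mathcal X^n$ and $\psi$ on $\mathcal Y^n$, let
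\begin{align}
\ip{\phi}{\psi}_{z^n}=\sum_{x^n,y^n}\phi(x^n)\psi(y^n)\prod_{i=1}^np_{XYZ}(x_i,y_i,z_i),\qquad
\ip{\phi}{\psi}=\sum_{z^n}\ip{\phi}{\psi}_{z^n}.
\end{align}

\begin{definition}\label{def:single}
A subset of $\mathbb R^k$ is \emph{definable} if it is described by a finite formula that uses real constants, $+$, $\times$, $\exp$, $<$, $=$, logical connectives, and quantifiers over real variables. For fixed alphabets, a \emph{single-letter formula} is a finite expression in $p_{XYZ}$ built from entropies, arithmetic operations, and suprema and infima over auxiliary random variables of bounded cardinality. The optimizations may be constrained by equalities and inequalities between such expressions.
\end{definition}

This includes Markov chain constraints and $n$-letter expressions for any fixed $n$. The zero set of a single-letter formula is definable, because each optimization is over finitely many real variables. Wilkie's o-minimality theorem \cite{Wilkie} states that \emph{every definable subset of $\mathbb R$ is a finite union of points and intervals}.

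The geometric mean of bounded, positive, invertible operators is
\begin{align}
M\#N=M^{1/2}\big(M^{-1/2}NM^{-1/2}\big)^{1/2}M^{1/2}.\label{eq:gm}
\end{align}
It satisfies $M\#N=N\#M$, and it is the largest self-adjoint $C$ with $\left(\begin{smallmatrix}M&C\\C&N\end{smallmatrix}\right)\succeq0$ \cite{PW,Ando}.

\subsection{SK Capacity Upper Bounds}\label{sec:upper}
Gohari and Anantharam \cite{GA} proved that $S(X;Y\|Z)$ is at most
\begin{align}
B_1(X;Y\|Z)=\inf_{p_{J|XYZ}}\Big[I(X;Y|J)+\max_{UV\to XY\to ZJ}\big(I(U;J|V)-I(U;Z|V)\big)\Big].\label{eq:B1}
\end{align}
This bound vanishes if there is a $J$ such that $X\to J\to Y$ is a Markov chain and $p_{Z|XY}$ is less noisy than $p_{J|XY}$. The example of \cite{PGR} has such a $J$. The refined conjecture in \cite[Section 1]{AG} is that every source with zero SK capacity has one.

\subsection{Conditions for a Positive SK Capacity}
\begin{theorem}[{\cite[Theorem 4 and Remark 1]{GGK}}]\label{thm:ggk}
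We have $S(X;Y\|Z)>0$ if and only if, for some $n$, there are two disjoint subsets of $\mathcal X^n$ and two disjoint subsets of $\mathcal Y^n$ whose respective indicator functions $a_1,a_2$ and $b_1,b_2$ satisfy
\begin{align}
\sum_{z^n}\sqrt{\ip{a_1}{b_1}_{z^n}\ip{a_2}{b_2}_{z^n}}>\sqrt{\ip{a_1}{b_2}\ip{a_2}{b_1}}.\label{eq:ggk}
\end{align}
\end{theorem}

Inequality \eqref{eq:ggk} for arbitrary non-negative functions also implies $S(X;Y\|Z)>0$. Indeed, by scaling we may assume $a_1+a_2\le1$ and $b_1+b_2\le1$. Alice draws $X'\in\{1,2,3\}$ with $\mathbb P[X'=i|X^n]=a_i(X^n)$ for $i=1,2$, and Bob draws $Y'$ in the same way. Theorem~\ref{thm:ggk} then applies to one copy of $(X',Y',Z^n)$.

\section{Main Results}\label{sec:main}
\subsection{General Sources}
\begin{theorem}\label{thm:undec}
No algorithm decides, given finite alphabets and a pmf $p_{XYZ}$ with positive rational values, whether $S(X;Y\|Z)>0$. This problem is many-one equivalent to the halting problem.
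\end{theorem}

In particular, the least $n$ in Theorem~\ref{thm:ggk} is not bounded by any computable function of the source. Also, no sound system of finite, mechanically checkable certificates covers all rational sources with zero capacity.

\begin{theorem}\label{thm:nosingle}
There are fixed finite alphabets for which $\{p_{XYZ}:S(X;Y\|Z)=0\}$ is not definable. For these alphabets, no single-letter formula has the same zero set as $S(X;Y\|Z)$.
\end{theorem}

Theorems~\ref{thm:undec} and~\ref{thm:nosingle} are proved in Sections~\ref{pf:undec} and~\ref{pf:nosingle}.

\begin{remark}
The proof of Theorem~\ref{thm:nosingle} uses $|\mathcal X|=|\mathcal Y|=4\cdot10^9$ and $|\mathcal Z|=8\cdot10^{10}$; we have not tried to reduce these numbers. The alphabets in Theorem~\ref{thm:undec} grow with the instance. Neither theorem excludes an algorithm that approximates the capacity to a given additive error. Nor do they exclude formulas with auxiliary random variables of unbounded cardinality, which can be far more expressive \cite{LiFO}.
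\end{remark}

We now state the two criteria.

\begin{theorem}\label{thm:converse}
Suppose that a real or complex Hilbert space carries vectors $\Omega$ and $v_z$ with $(\Omega,v_z)=1$ for all $z$, and bounded positive semidefinite operators $A_x,B_y$, such that for all $x,y$
\begin{align}
A_xB_y=B_yA_x,\qquad(\Omega,A_xB_y\Omega)=p_{XY}(x,y),\qquad A_xB_y\succeq\sum_zp_{XYZ}(x,y,z)\,v_zv_z^*.\label{eq:model}
\end{align}
Then $S(X;Y\|Z)=0$.
\end{theorem}

The operators $A_x$ need not commute with one another. The proof, in Section~\ref{pf:converse}, uses the geometric mean. Its connection with classical fidelity appears in \cite{Matsumoto}. Related four-operator inequalities give zero distillable key for quantum states in \cite{OpenAI,Blakaj}, and the proof in \cite{Blakaj} also uses the geometric mean.

\begin{remark}\label{rem:check}
Suppose that $A_xB_y\Omega=\sum_zp_{XYZ}(x,y,z)v_z$. Then the second condition in \eqref{eq:model} holds. Furthermore, the difference of the two sides of the third condition annihilates $\Omega$. It therefore suffices to check the third condition on vectors orthogonal to $\Omega$.
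\end{remark}

\begin{theorem}\label{thm:sym}
Let $a,f_1,f_2$ be real functions on $\mathcal X^n$ and let $b,g_1,g_2$ be real functions on $\mathcal Y^n$, with $a$ and $b$ strictly positive. Suppose that
\begin{align}
\ip{f_l}{b}_{z^n}=\ip{a}{g_l}_{z^n}\qquad\text{for all }z^n\text{ and }l=1,2.\label{eq:hidden}
\end{align}
If $\ip{f_1}{g_2}\ne\ip{f_2}{g_1}$, then $S(X;Y\|Z)>0$.
\end{theorem}

Theorem~\ref{thm:sym} is proved in Section~\ref{pf:sym}. It shows that zero capacity forces exact identities. An arbitrarily small violation of one of them yields a key.

\subsection{Matrix Sources}
We use structures in which two elements can be multiplied, but longer products are not defined.

\begin{definition}
A \emph{partial algebra} $\sA=(\sV,\sU)$ consists of the following.
\begin{itemize}
\item A real vector space $\sV$ with a linear involution $*$ and a finite basis $\mathcal B=\mathcal B^*$ that contains an element $1=1^*$.
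\item A quotient space $\sU$ of $\sV\otimes\sV$ in which $v\otimes1=1\otimes v$ for all $v$.
\end{itemize}
We write $vw$ for the class of $v\otimes w$ in $\sU$, and abbreviate $v1$ to $v$. A \emph{trace} is a linear functional $\tau$ on $\sU$ with $\tau(1)=1$, $\tau(vw)=\tau(wv)$, and $\tau(v^*)=\tau(v)$.
\end{definition}

\begin{definition}
An element $u\in\sV$ is \emph{unitary} if $uu^*=u^*u=1$. A triple $(u,v,w)$ of unitaries is a \emph{triangle} if
\begin{align}
uv=w,\quad wv^*=u,\quad u^*w=v,\quad v^*u^*=w^*,\quad vw^*=u^*,\quad w^*u=v^*.\label{eq:triangle}
\end{align}
The group $\Gamma(\sA)$ has the unitaries as generators, and one relation $u\cdot v=w$ for each triangle.
\end{definition}

For each unitary $u$, the triples $(1,u,u)$, $(u,1,u)$, and $(u,u^*,1)$ are triangles. If $(u,v,w)$ is a triangle, then so is $(w,v^*,u)$.

\begin{definition}
Let $\mathcal R$ be a real unital associative $*$-algebra with a linear functional $\tr$ such that $\tr(1)=1$, $\tr(MN)=\tr(NM)$, $\tr(M^*)=\tr(M)$, and $\tr(M^*M)\ge0$. A \emph{realization} of $(\sA,\tau)$ in $\mathcal R$ is a linear map $\pi:\sV\to\mathcal R$ with the following properties:
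\begin{itemize}
\item $\pi(1)=1$, and $\pi(v^*)=\pi(v)^*=\pi(v)^{-1}$ for $v\in\mathcal B$;
\item $\pi(vw):=\pi(v)\pi(w)$ is well defined on $\sU$, and $\tau=\tr\circ\,\pi$.
\end{itemize}
\end{definition}

Fix $q=10^4$. Let $M_k(\sV)$ be the space of $k\times k$ matrices with entries in $\sV$, with $(E_{st}v)^*=E_{ts}v^*$. The product of two such matrices lies in $M_k(\sU)$. We extend $\tau$ to $M_k(\sU)$ by averaging it over the diagonal entries.

\begin{definition}\label{def:matrix}
Let $\mathcal X=\mathcal Y=\{\pm1\}\times[q]^2\times\mathcal B$ and $|\mathcal Z|=2q^2|\mathcal B|^2$. A \emph{matrix source} over $(\sA,\tau)$ is a pmf of the form
\begin{align}
p_{XYZ}(x,y,z)=\frac{\ell_z(\alpha_x\alpha_y)}{|\mathcal X|^2},\qquad
\alpha_{(\epsilon,s,t,v)}=\Id+\epsilon\delta\,(E_{st}v+E_{ts}v^*),
\end{align}
where $\delta>0$ and the $\ell_z$ are linear functionals on $M_q(\sU)$ with $\sum_z\ell_z=\tau$.
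\end{definition}

\begin{theorem}\label{thm:matrix}
Let $\sA$ be a partial algebra with a trace $\tau$.
\begin{enumerate}
\item There is a matrix source over $(\sA,\tau)$, with all probabilities positive, that has zero SK capacity if $(\sA,\tau)$ has a realization. If $\sU$ and $\tau$ are given by rational data, this source is rational and can be computed from these data alone.
\item If two unitaries $\xi,\eta$ are conjugate in $\Gamma(\sA)$ and $\tau(\xi)\ne\tau(\eta)$, then every matrix source over $(\sA,\tau)$ has positive SK capacity.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:matrix} is proved in Section~\ref{pf:matrix}. It is essential that $q$ does not depend on the length of the derivation that $\xi$ and $\eta$ are conjugate. Only the blocklength of the code does.

\subsection{Ternary Source Example}
Let $\mathcal X=\mathcal Y=\mathbb Z_3$ and $\mathcal Z=\mathbb Z_3\cup\{+,-\}$. The following table lists $900\,p_{XYZ}(x,y,z)$:
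\begin{align}
\begin{array}{c|cccc}
 & z\in\{x,y\} & z\in\mathbb Z_3\setminus\{x,y\} & z=+ & z=-\\\hline
y=x & 44&4&26&26\\
y=x+1&23&3&27&22\\
y=x-1&23&3&22&27
\end{array}\label{eq:table}
\end{align}

\begin{theorem}\label{thm:example}
The source \eqref{eq:table} satisfies $S(X;Y\|Z)=0<B_1(X;Y\|Z)$.
\end{theorem}

Thus the bound \eqref{eq:B1} is not tight, and the conjecture of \cite{AG} recalled in Section~\ref{sec:upper} is false. The proof, in Section~\ref{pf:example}, does not use Theorem~\ref{thm:matrix}.

\section{Proofs}\label{sec:proofs}
\subsection{Proof of Theorem~\ref{thm:converse}}\label{pf:converse}
Fix $n$, non-negative functions $a_1,a_2,b_1,b_2$, and $\epsilon>0$. On the $n$-fold tensor power of the Hilbert space, let $v_{z^n}=\bigotimes_kv_{z_k}$ and
\begin{align*}
\mathbf A_i=\epsilon\Id+\sum_{x^n}a_i(x^n)\bigotimes_kA_{x_k},\qquad
\mathbf B_i=\epsilon\Id+\sum_{y^n}b_i(y^n)\bigotimes_kB_{y_k}.
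\end{align*}
Inequalities between positive semidefinite operators can be tensored. Hence \eqref{eq:model} gives $\mathbf A_i\mathbf B_i\succeq\sum_{z^n}\ip{a_i}{b_i}_{z^n}v_{z^n}v_{z^n}^*$. It follows that
\begin{align*}
\begin{pmatrix}\mathbf A_1\mathbf B_1&C\\C&\mathbf A_2\mathbf B_2\end{pmatrix}\succeq0,\qquad\text{where }
C=\sum_{z^n}\sqrt{\ip{a_1}{b_1}_{z^n}\ip{a_2}{b_2}_{z^n}}\;v_{z^n}v_{z^n}^*.
\end{align*}
Each $\mathbf A_i$ commutes with each $\mathbf B_j$. The maximality of the geometric mean, formula \eqref{eq:gm}, and symmetry give
\begin{align*}
C\preceq(\mathbf A_1\mathbf B_1)\#(\mathbf A_2\mathbf B_2)=(\mathbf A_1\#\mathbf A_2)(\mathbf B_1\#\mathbf B_2)=(\mathbf A_1\mathbf B_2)\#(\mathbf A_2\mathbf B_1).
\end{align*}
Positivity of the block matrix that characterizes $M\#N$ implies $(w,(M\#N)w)^2\le(w,Mw)(w,Nw)$. Take $w=\Omega^{\otimes n}$ and let $\epsilon\to0$. We obtain $(w,Cw)\le\sqrt{\ip{a_1}{b_2}\ip{a_2}{b_1}}$. Since $(w,Cw)$ is the left side of \eqref{eq:ggk}, that inequality never holds. Theorem~\ref{thm:ggk} gives $S(X;Y\|Z)=0$.

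\subsection{Proof of Theorem~\ref{thm:sym}}\label{pf:sym}
Assume that $S(X;Y\|Z)=0$. We first show that, at every blocklength and for all $a,b>0$ and real $f,g$,
\begin{align}
\ip{f}{b}_{z^n}=\ip{a}{g}_{z^n}\ \text{ for all }z^n\quad\Longrightarrow\quad\ip fg\ge0.\label{eq:pos}
\end{align}
For small $\epsilon>0$, take $a_1=a+\epsilon f$, $a_2=a-\epsilon f$, $b_1=b-\epsilon g$, and $b_2=b+\epsilon g$. Then
\begin{align*}
\ip{a_1}{b_1}_{z^n}=\ip{a_2}{b_2}_{z^n}=\ip ab_{z^n}-\epsilon^2\ip fg_{z^n}.
\end{align*}
The left side of \eqref{eq:ggk} is therefore $\ip ab-\epsilon^2\ip fg$. The right side is at most $\frac12(\ip{a_1}{b_2}+\ip{a_2}{b_1})=\ip ab+\epsilon^2\ip fg$. As \eqref{eq:ggk} fails, \eqref{eq:pos} follows.

Now extend the pairings bilinearly to complex functions. The number $\zeta=\ip{f_1-\mathrm if_2}{g_1+\mathrm ig_2}$ has imaginary part $\ip{f_1}{g_2}-\ip{f_2}{g_1}\ne0$. Hence $\operatorname{Re}\zeta^k<0$ for some $k\ge1$. Let $F=(f_1+\mathrm if_2)^{\otimes k}$ and $G=(g_1+\mathrm ig_2)^{\otimes k}$. By \eqref{eq:hidden}, we have $\ip{F}{b^{\otimes k}}_{z^{nk}}=\ip{a^{\otimes k}}{G}_{z^{nk}}$ for all $z^{nk}$. Applying \eqref{eq:pos} to the real and imaginary parts gives
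\begin{align*}
0\le\ip{\operatorname{Re}F}{\operatorname{Re}G}+\ip{\operatorname{Im}F}{\operatorname{Im}G}=\operatorname{Re}\zeta^k,
\end{align*}
which is a contradiction.

\subsection{Proof of Theorem~\ref{thm:matrix}}\label{pf:matrix}
\noindent\textbf{Part 1:}
List the $D=q^2|\mathcal B|^2$ matrices $E_{st}(vw)$, with $v,w\in\mathcal B$, as $G_1,\dots,G_D$. They span $M_q(\sU)$. Choose linear functionals $\kappa_c$ such that $M=\sum_c\kappa_c(M)G_c$ for all $M$. Let $\mathcal Z=\{\pm\}\times[D]$ and
\begin{align*}
\ell_{\pm,c}(M)=\frac{\tau(M)}{2D}\pm\kappa_c\big(M-\tau(M)\Id\big).
\end{align*}
Then $\sum_z\ell_z=\tau$ and $\ell_z(\Id)>0$. Take $\delta=1/k$, where $k\ge8$ is the least integer for which all $\ell_z(\alpha_x\alpha_y)$ are positive. The $\alpha_x$ average to $\Id$, so we obtain a pmf. For rational data, all these choices can be made by rational linear algebra.

Suppose that $\pi$ is a realization, and apply it to matrices entrywise. Give $M_q(\mathcal R)$ the inner product $(M,N)=q^{-1}\sum_s\tr((M^*N)_{ss})$, divide out the null vectors, and complete. Let $\Omega=\Id$. Let $|\mathcal X|A_x$ be left multiplication by $\pi(\alpha_x)$, and let $|\mathcal X|B_y$ be right multiplication by $\pi(\alpha_y)$. These two operators are self-adjoint and commute. Multiplication by $E_{st}\pi(v)$ on either side is a contraction for $v\in\mathcal B$, so their spectra lie in $[3/4,5/4]$. Define
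\begin{align*}
v_{\pm,c}=\Omega\pm\tfrac12\big(\pi(G_c)-\tau(G_c)\Omega\big).
\end{align*}
The vector in parentheses is the component of $\pi(G_c)$ orthogonal to $\Omega$. It has norm at most one.

For $M=\alpha_x\alpha_y$, direct substitution gives $\sum_z\ell_z(M)v_z=\pi(M)=|\mathcal X|^2A_xB_y\Omega$. For $w\perp\Omega$, we have
\begin{align*}
\sum_z\ell_z(M)(v_z,w)^2\le\frac{\tau(M)}4\|w\|^2\le\frac{25}{64}\|w\|^2\le\frac9{16}\|w\|^2\le|\mathcal X|^2(w,A_xB_yw).
\end{align*}
Remark~\ref{rem:check} and Theorem~\ref{thm:converse} give $S(X;Y\|Z)=0$.

\medskip
\noindent\textbf{Part 2:}
We construct large matrices that satisfy an analogue of the hypotheses of Theorem~\ref{thm:sym}. We then bring them into a form that fits inside a tensor power of the source.

Call the elements of $M_2(\sV)$ \emph{labels}. Real numbers and real $2\times2$ matrices are regarded as labels by means of $1\in\sV$. A \emph{system} on a finite vertex set $\mathcal P$ consists of six self-adjoint $\mathcal P\times\mathcal P$ matrices $a,b,f_1,g_1,f_2,g_2$, whose entries are labels, such that
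\begin{align}
f_1b=ag_1,\qquad f_2b=ag_2.\label{eq:system}
\end{align}
Its \emph{defect} is $\sum_{i\in\mathcal P}\tau\big((f_1g_2-f_2g_1)(i,i)\big)$. An \emph{edge} is a pair $\{i,j\}$ with $i\ne j$ at which one of the six matrices is non-zero. We consider three types of edges, according to the entries at $(i,j)$:
\begin{itemize}
\item Type 1: $a=b=0$, $f_1=g_1$, and $f_2=g_2$.
\item Type 2: $f_1=g_1=f_2=g_2=0$.
\item Type 3: $a$ and $b$ are distinct real numbers with $|b|<1$, and for each $l$ the entries $f_l,g_l$ are real multiples of one self-adjoint label $\theta_l$.
\end{itemize}
A system is \emph{admissible} if every edge has one of these types and the vertices can be colored with $q/4$ colors subject to two conditions:
\begin{itemize}
\item Adjacent vertices have different colors.
\item If $\{i,j\}$ has type 2 or 3, then no other neighbor of $i$ has the color of $j$.
\end{itemize}
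Let $\sS$ be the space of self-adjoint elements of $M_q(\sV)$. Elements of $\sS^{\otimes n}$ are multiplied factor by factor, with values in $M_q(\sU)^{\otimes n}$. The next two lemmas are proved in the Appendix.

\begin{lemma}\label{lem:queue}
Let $\xi,\eta$ be unitaries that are conjugate in $\Gamma(\sA)$. For every sufficiently large $m$, and then every sufficiently large $N$, there are unitaries $u_0,\dots,u_{N-1}$ and $r_0=\xi,r_1,\dots,r_{N-m}=\eta$ such that $u_k=1$ for $k<m$ and for $k\ge N-m$, and
\begin{align}
r_ku_{k+m}=u_kr_{k+1},\qquad r_{k+1}u_{k+m}^*=u_k^*r_k\qquad(0\le k<N-m).\label{eq:queue}
\end{align}
\end{lemma}

\begin{lemma}\label{lem:embed}
Let $n=|\mathcal P|+\binom{|\mathcal P|}2$. An admissible system on $\mathcal P$ with non-zero defect yields elements $\hat a,\hat b,\hat f_1,\hat g_1,\hat f_2,\hat g_2$ of $\sS^{\otimes n}$ such that
\begin{align}
\hat f_1\hat b=\hat a\hat g_1,\qquad\hat f_2\hat b=\hat a\hat g_2,\qquad\tau^{\otimes n}(\hat f_1\hat g_2)\ne\tau^{\otimes n}(\hat f_2\hat g_1).\label{eq:hat}
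\end{align}
For fixed $\mathcal P$, the elements $\hat a,\hat b$ tend to $\Id$ as $a,b$ tend to $\Id$.
\end{lemma}

\subsubsection{A system with non-zero defect}
Apply Lemma~\ref{lem:queue} to $(\xi,\eta)$ and to $(\xi^*,\eta^*)$, with the same $m\ge2$ and $N>2m$. Place the two solutions on the diagonal of $2\times2$ matrices. This gives labels $u_k,r_k$ that satisfy \eqref{eq:queue}, with $r_0=\operatorname{diag}(\xi,\xi^*)$ and $r_{N-m}=\operatorname{diag}(\eta,\eta^*)$. Let $\sigma=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. The labels $\sigma r_0$ and $\sigma r_{N-m}$ are self-adjoint.

Fix a small $\lambda>0$. Define symmetric real matrices indexed by $0,\dots,m$:
\begin{align*}
H(i,j)=\begin{cases}1&i+j=m\\\lambda&i+j=m+1\\0&\text{otherwise,}\end{cases}\qquad
T(i,j)=\begin{cases}(-\lambda)^{m-i-j}&i+j\le m\\0&\text{otherwise.}\end{cases}
\end{align*}
With $e_0,\dots,e_m$ the standard basis, we have $HT=\Id$, $He_0=e_m$, and $Te_m=e_0$. The matrix $H^2$ is tridiagonal. Its diagonal is $(1,1+\lambda^2,\dots,1+\lambda^2)$, and the entries next to the diagonal equal $\lambda$.

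The vertex set is $\mathbb Z_{2N}$. It contains the intervals $\mathcal I=\{0,\dots,m\}$ and $\mathcal I'=N+\mathcal I$, both of which we index by $0,\dots,m$. The remaining vertices are $k+m$ and $-k$ for $1\le k<N-m$. In the following definitions, unspecified entries are zero.
\begin{itemize}
\item Let $b(i,i+1)=\lambda u_i$ and $b(i+1,i)=\lambda u_i^*$ for $0\le i<N$. Let $b(i,i)=1+\lambda^2$ for $0<i<N$, and $b(i,i)=1$ for the other vertices.
\item Let $a(i,j)=\sigma\,b(-i,-j)\,\sigma$ and $f_2(i,-i)=g_2(i,-i)=\sigma$.
\item On $\mathcal I\times\mathcal I$, let $f_1=T\otimes\sigma r_0$ and $g_1=H\otimes\sigma r_0$.
\item On $\mathcal I'\times\mathcal I'$, let $f_1=H\otimes\sigma r_{N-m}$ and $g_1=T\otimes\sigma r_{N-m}$.
\item For $1\le k<N-m$, let $f_1$ and $g_1$ both have the entry $\sigma r_k$ at $(-k,k+m)$ and its adjoint at $(k+m,-k)$.
\end{itemize}
The identity $f_2b=ag_2$ is immediate. The restriction of $(a,b)$ is $(\Id,H^2)$ on $\mathcal I$ and $(H^2,\Id)$ on $\mathcal I'$. We check $f_1b=ag_1$ row by row.
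\begin{itemize}
\item \emph{Rows in $\mathcal I$.} On the columns in $\mathcal I$, both sides equal $H\otimes\sigma r_0$. Since $Te_m=e_0$, the only other entry is at $(0,m+1)$. There the two sides are $\lambda\sigma r_0u_m$ and $\lambda\sigma u_0r_1$.
\item \emph{Rows in $\mathcal I'$.} On the columns in $\mathcal I'$, both sides equal $H\otimes\sigma r_{N-m}$. Since $He_0=e_m$, the only other entry is at $(N+m,N-1)$. There the two sides are $\lambda\sigma r_{N-m}u_{N-1}^*$ and $\lambda\sigma u_{N-m-1}^*r_{N-m-1}$.
\item \emph{Row $k+m$.} Both sides have the single entry $(\sigma r_k)^*$, in column $-k$.
\item \emph{Row $-k$.} Only the columns $k+m-1$, $k+m$, $k+m+1$ occur. The entries are
\begin{align*}
f_1b&:\quad\lambda\sigma r_ku_{k+m-1}^*,\quad(1+\lambda^2)\sigma r_k,\quad\lambda\sigma r_ku_{k+m},\\
ag_1&:\quad\lambda\sigma u_{k-1}^*r_{k-1},\quad(1+\lambda^2)\sigma r_k,\quad\lambda\sigma u_kr_{k+1}.
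\end{align*}
For $k=1$ and $k=N-m-1$, we have used $He_0=e_m$ and $Te_m=e_0$, respectively.
\end{itemize}
In every case the two sides agree by \eqref{eq:queue}, so we have a system.

Only the entries of $f_1$ and $g_1$ at positions $(i,-i)$ contribute to the defect. These entries vanish unless $i\in\{0,N\}$. Since $T(0,0)=(-\lambda)^m$ and $H(0,0)=0$, the defect is
\begin{align}
(-\lambda)^m\big(\tau(\xi)-\tau(\eta)\big)\ne0.
\end{align}

\subsubsection{Making the system admissible}
The matrix $T$ has rows with many non-zero entries. We remove this difficulty with an extended Krylov basis, a device from numerical linear algebra \cite{DK}. Let $K_j=\operatorname{span}\{H^ie_0:|i|\le j\}$. Let $L_0=K_0$, and let $L_j$ be the orthogonal complement of $K_{j-1}$ in $K_j$. Each layer $L_j$ has dimension at most two. The layers span $\mathbb R^{m+1}$, because the vectors $H^{2i}e_0$ already do. Both $H$ and $T$ are symmetric and map $K_j$ into $K_{j+1}$. Hence $H$, $T$, and $H^2$ connect only layers whose indices differ by at most two. Also $e_m\in L_1$.

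On each of $\mathcal I$ and $\mathcal I'$, change to an orthonormal basis that consists of $e_0$ and bases of the other layers. The new basis vectors replace the old vertices of the interval. This orthogonal change preserves \eqref{eq:system} and the defect. Let $\Lambda(i,j)=1$ if $i,j$ belong to the same interval and to layers whose indices differ by at most two, including the case $i=j$. Let $\Lambda(i,j)=0$ otherwise.

Next we double every vertex. With $P_\pm=\frac12\left(\begin{smallmatrix}1&\pm1\\\pm1&1\end{smallmatrix}\right)$ and $0<\mu<\lambda$, replace $a,b,f_l,g_l$ by
\begin{align*}
a\otimes P_++(\Id+\mu\Lambda)\otimes P_-,\qquad b\otimes P_++\Id\otimes P_-,\qquad f_l\otimes P_+,\qquad g_l\otimes P_+.
\end{align*}
This again preserves \eqref{eq:system} and the defect. If $\Lambda(i,j)=1$, the new entries of $a-b$ between copies of $i$ and $j$ are the real numbers $\frac12((a-b)(i,j)\pm\mu)$. Choose $\mu$ so that none of them vanishes. For small $\lambda$, all edges inside a doubled interval then have type 3. Here $\theta_1$ is $\sigma r_0$ or $\sigma r_{N-m}$, and $\theta_2=\sigma$. Every other edge comes either from $a,b$ alone and has type 2, or from $f_l=g_l$ alone and has type 1.

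It remains to color the vertices. Divide them into five regions: the doubled sets $\mathcal I\setminus\{0\}$ and $\mathcal I'\setminus\{N\}$, their respective \emph{mirror} regions, which are the doubled sets $\{-m,\dots,-1\}$ and $\{N-m,\dots,N-1\}$, and the rest. Edges between a region and its mirror come from $f_2=g_2$ and have type 1. Delete these edges. A vertex of a doubled interval now has at most $19$ neighbors inside that interval and at most $2$ outside. Any other vertex has at most $11$ neighbors. A greedy coloring with $21^2+1=442$ colors gives distinct colors to vertices at distance one or two in this graph. Refine the coloring by the region. The resulting $2210\le q/4$ colors satisfy both coloring conditions in the full graph.

We have thus found admissible systems with non-zero defect on $4N$ vertices, with $a,b\to\Id$ as $\lambda\to0$.

\subsubsection{The code}
Take $n$ from Lemma~\ref{lem:embed}; it does not depend on $\lambda$. For a real function $\phi$ on $\mathcal X^n=\mathcal Y^n$, let
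\begin{align*}
\Phi(\phi)=|\mathcal X|^{-n}\sum_{x^n}\phi(x^n)\,\alpha_{x_1}\otimes\dots\otimes\alpha_{x_n}.
\end{align*}
Definition~\ref{def:matrix} gives
\begin{align}
\ip\phi\psi_{z^n}=(\ell_{z_1}\otimes\dots\otimes\ell_{z_n})\big(\Phi(\phi)\Phi(\psi)\big),\qquad
\ip\phi\psi=\tau^{\otimes n}\big(\Phi(\phi)\Phi(\psi)\big).\label{eq:transfer}
\end{align}
The $\alpha_x$ span $\sS$ and average to $\Id$. So the linear map $\Phi$ is onto $\sS^{\otimes n}$ and sends the constant function $1$ to $\Id$. For small $\lambda$, the elements $\hat a$ and $\hat b$ therefore have strictly positive preimages. Choose any preimages of $\hat f_l$ and $\hat g_l$. By \eqref{eq:hat} and \eqref{eq:transfer}, these six functions satisfy the hypotheses of Theorem~\ref{thm:sym}. Hence $S(X;Y\|Z)>0$.

\subsection{Proof of Theorem~\ref{thm:undec}}\label{pf:undec}
One can search through all $n$ and all sets in Theorem~\ref{thm:ggk}, and verify the strict inequality \eqref{eq:ggk} whenever it holds. Thus positivity reduces to the halting problem.

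For the other direction, we use the Novikov--Boone theorem in the following form \cite[Ch. 12]{Rotman}. There is a finitely presented group $G_0$ such that the halting problem many-one reduces to deciding whether a word $\omega$ equals $1$ in $G_0$. Given $\omega$, present the free product $G=G_0*\langle t\rangle$ with an extra generator $\gamma=\omega t\omega^{-1}t^{-1}$. If $\omega=1$ then $\gamma=1$. Otherwise $\gamma$ has infinite order.

Triangulate the presentation complex, dividing each generator loop into three edges. This gives a computable finite connected simplicial complex with fundamental group $G$ at a base vertex $o_0$. The element $\gamma$ is represented by a closed edge path $(o_0,o_1,o_2,o_0)$.

Let $\mathcal B$ consist of five symbols $1,h,h^*,e,e^*$ and all oriented edges $[o,o']$, with $[o,o']^*=[o',o]$. Define $\sU$ by imposing $v1=1v$, unitarity of all elements of $\mathcal B$, and the relations \eqref{eq:triangle} for the triples
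\begin{align*}
([o_0,o_1],[o_1,o_2],e),\qquad(h,[o_0,o_2],e),\qquad([o,o'],[o',o''],[o,o''])\ \text{ for each face }\{o,o',o''\}.
\end{align*}
For $v,w\in\mathcal B$, let $\tau(vw)=1$ if $w=v^*$ and $\tau(vw)=0$ otherwise. This is a well-defined trace: it respects $v1=1v$ and unitarity, and it vanishes on both sides of every other imposed relation. The reduction outputs the source from part 1 of Theorem~\ref{thm:matrix}.

Suppose that $\omega=1$. The closed path is null-homotopic, so the face relations give
\begin{align*}
h=[o_0,o_1]\cdot[o_1,o_2]\cdot[o_2,o_0]=1\quad\text{in }\Gamma(\sA).
\end{align*}
But $\tau(h)=0\ne\tau(1)$. The SK capacity is positive by part 2 of Theorem~\ref{thm:matrix}.

Suppose that $\omega\ne1$. Fix a spanning tree. Let $\gamma_{oo'}\in G$ be the class of the edge $[o,o']$, with both ends joined to $o_0$ through the tree. Let $F$ be the free group on the vertices. Map $\mathcal B$ to $G\times F$ by
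\begin{align*}
\pi([o,o'])=(\gamma_{oo'},o^{-1}o'),\qquad\pi(h)=(\gamma,1),\qquad\pi(e)=\pi([o_0,o_1])\,\pi([o_1,o_2]),
\end{align*}
together with $\pi(1)=1$ and $\pi(v^*)=\pi(v)^{-1}$. All imposed relations hold in $G\times F$. The second coordinate separates the elements of $\mathcal B$, except within $\{1,h,h^*\}$, $\{e,[o_0,o_2]\}$, and $\{e^*,[o_2,o_0]\}$. The first coordinate separates these, since $\gamma^2\ne1$. Thus $\pi(v)\pi(w)=1$ if and only if $w=v^*$. So $\pi$ is a realization in the real group algebra of $G\times F$, with $\tr$ the coefficient of the identity. The SK capacity is zero by part 1 of Theorem~\ref{thm:matrix}.

\subsection{Proof of Theorem~\ref{thm:nosingle}}\label{pf:nosingle}
We link two copies of the Baumslag--Solitar relation $scs^{-1}=c^2$ by a rotation through an angle $\theta\in(0,\pi)$. Let $\mathcal B$ have $20$ elements: the symbols $j^0=1,j^1,j^2,j^3$, with exponents modulo $4$ and $(j^k)^*=j^{-k}$, and the symbols $c_l,h_l,s_l,t_l$ for $l=1,2$, together with their adjoints. For real $\varphi$, put
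\begin{align*}
d_\varphi=\tfrac12(1+j^2)+\tfrac12(1-j^2)\cos\varphi+\tfrac12(j^1-j^3)\sin\varphi\in\sV.
\end{align*}
Define $\sA_\theta$ by imposing $v1=1v$, unitarity of all elements of $\mathcal B$, and the relations \eqref{eq:triangle} for
\begin{align*}
(j^k,j^{k'},j^{k+k'}),\quad(c_l,c_l,h_l),\quad(s_l,c_l,t_l),\quad(h_l,s_l,t_l),\quad(c_1,d_\theta,c_2),\quad(d_\theta,c_1,c_2).
\end{align*}
The $j^k$ multiply as in the group algebra of $\mathbb Z_4$. Hence every $d_\varphi$ is unitary, and every $(d_\varphi,d_\psi,d_{\varphi+\psi})$ is a triangle.

The alphabets in Definition~\ref{def:matrix} do not depend on $\theta$. Suppose that the set of sources with zero SK capacity on these alphabets is definable. Let $\Theta$ be the set of values $\cos\theta$ for which there exist a trace $\tau$ on $\sA_\theta$ with $\tau(c_1)\ne\tau(c_2)$ and a matrix source over $(\sA_\theta,\tau)$ with zero SK capacity. Then $\Theta$ is definable. Indeed, we may quantify over $\delta$ and over the finitely many coefficients of $\tau$ and $\ell_z$, viewed as functionals on $\sV\otimes\sV$ and $M_q(\sV\otimes\sV)$. The requirement that they respect the relations is polynomial in these coefficients, $\cos\theta$, and $\sin\theta=\sqrt{1-\cos^2\theta}$.

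\textbf{Claim 1:} \emph{If $k\ge4$ is a power of two, then $\cos(2\pi/k)\notin\Theta$.}

Let $\theta=2\pi/k$. In $\Gamma(\sA_\theta)$ we have $d_\theta^k=d_{2\pi}=1$ and $c_2=c_1d_\theta=d_\theta c_1$. Thus $c_1^k=c_2^k$. Since $s_lc_ls_l^{-1}=c_l^2$, each $c_l$ is conjugate to $c_l^k$. So $c_1$ and $c_2$ are conjugate, and part 2 of Theorem~\ref{thm:matrix} proves the claim.

\textbf{Claim 2:} \emph{If $k\ge3$ is odd, then $\cos(2\pi/k)\in\Theta$.}

Let $\theta=2\pi/k$ and $\zeta=\exp(\mathrm i\theta)$. Let $\mathcal R$ be the algebra of complex matrices of size $k(k-1)$, with $\tr$ the real part of the normalized trace. With $0\le i<k(k-1)$, define
\begin{align*}
\pi(c_1)=\operatorname{diag}\big(\zeta^{\lfloor i/(k-1)\rfloor}\big),\qquad\pi(c_2)=\operatorname{diag}\big(\zeta^{1+\lfloor i/k\rfloor}\big).
\end{align*}
Since $0\le i/(k-1)-i/k<1$, each diagonal entry of $\pi(c_2)\pi(c_1)^{-1}$ is $\zeta$ or $1$. Let $\pi(j^1)$ be diagonal, with entry $\mathrm i$ in the first case and $1$ in the second. Map the other $j$ symbols to its powers. Then $\pi(d_\theta)=\pi(c_2)\pi(c_1)^{-1}$.

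The eigenvalues of $\pi(c_1)$ are all the $k$th roots of unity, with equal multiplicities. Those of $\pi(c_2)$ are the $k$th roots of unity other than $1$, again with equal multiplicities. As $k$ is odd, squaring permutes each of these sets. So there are permutation matrices $\pi(s_l)$ with $\pi(s_l)\pi(c_l)=\pi(c_l)^2\pi(s_l)$. Put $\pi(h_l)=\pi(c_l)^2$, $\pi(t_l)=\pi(s_l)\pi(c_l)$, and $\pi(v^*)=\pi(v)^*$. This realizes the trace $\tau=\tr\circ\,\pi$, which has $\tau(c_1)=0$ and $\tau(c_2)=-1/(k-1)$. Part 1 of Theorem~\ref{thm:matrix} proves the claim.

By the two claims, every interval $(1-\epsilon,1)$ meets both $\Theta$ and its complement. So $\Theta$ is not a finite union of points and intervals, which contradicts Wilkie's theorem.

\subsection{Proof of Theorem~\ref{thm:example}}\label{pf:example}
Consider the real $2\times2$ matrices with $(M,N)=\frac12\operatorname{Tr}(M^{\mathsf T}N)$. An orthonormal basis is $\Omega=\Id$, $\sigma_1=\operatorname{diag}(1,-1)$, $\sigma_2=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$, and $\sigma_3=\sigma_1\sigma_2$. For $x\in\mathbb Z_3$, let $\nu_x=\sigma_1\cos\frac{2\pi x}3+\sigma_2\sin\frac{2\pi x}3$ and $\alpha_x=\Id+\nu_x/5$. Then
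\begin{align*}
M:=\alpha_x\alpha_y=\Id+\frac{\nu_x+\nu_y}5+\frac1{25}\Big(\Id\cos\frac{2\pi(y-x)}3+\sigma_3\sin\frac{2\pi(y-x)}3\Big).
\end{align*}
Comparison with \eqref{eq:table} shows that
\begin{align}
9p_{XYZ}(x,y,z)=\tfrac16(\Id+4\nu_z,M)\quad(z\in\mathbb Z_3),\qquad
9p_{XYZ}(x,y,\pm)=\tfrac14\big(\Id\pm\tfrac5{\sqrt3}\sigma_3,M\big).\label{eq:slices}
\end{align}

Let $3A_x$ be left multiplication by $\alpha_x$, and let $3B_y$ be right multiplication by $\alpha_y$. Let $v_z=\Id+\nu_z$ for $z\in\mathbb Z_3$, and let $v_\pm=\Id\pm\frac{2\sqrt3}5\sigma_3$. From \eqref{eq:slices} we get $\sum_z9p_{XYZ}(x,y,z)v_z=M=9A_xB_y\Omega$. The weights $9p_{XYZ}(x,y,z)$ sum to at most $13/25$ over $\mathbb Z_3$, and also over $\{+,-\}$. For $w\perp\Omega$, it follows that
\begin{align*}
\sum_z9p_{XYZ}(x,y,z)(v_z,w)^2\le\tfrac{13}{25}\|w\|^2\le\tfrac{16}{25}\|w\|^2\le9(w,A_xB_yw).
\end{align*}
Remark~\ref{rem:check} and Theorem~\ref{thm:converse} give $S(X;Y\|Z)=0$.

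Let $\mathcal L$ be the span of the five $3\times3$ matrices $p_{XYZ}(\cdot,\cdot,z)$. We show that $\mathcal L$ contains no matrix of rank one. By \eqref{eq:slices}, its elements have the form $[\operatorname{Tr}(C\alpha_x\alpha_y)]_{x,y}$ for a real matrix $C$. The $\alpha_x$ are a basis of the symmetric $2\times2$ matrices. The left kernel of the form $\operatorname{Tr}(C\alpha\beta)$ on this space consists of those $\alpha$ for which $C\alpha$ is antisymmetric. If $C$ is invertible, this kernel has dimension at most one. If $C$ has rank one, the condition forces $C\alpha=0$, and the dimension is one. So every non-zero element of $\mathcal L$ has rank at least two.

Let $\psi_1,\dots,\psi_k$ be a basis of the orthogonal complement of $\mathcal L$, scaled so that $|\psi_i(x,y)|\le1$. In \eqref{eq:B1}, take $V$ constant and $U$ binary with $\mathbb P[U=1|X,Y]=(1+\psi_i(X,Y))/2$. Then $U$ is uniform and independent of $Z$. Pinsker's inequality gives $I(U;J)\ge\frac12\mathbb E\big[\mathbb E[\psi_i|J]^2\big]$. Averaging over $i$, we obtain
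\begin{align*}
B_1(X;Y\|Z)\ge\min_{r_{XY}}\Big[I_r(X;Y)+\frac1{2k}\sum_{i=1}^k(\mathbb E_r\psi_i)^2\Big].
\end{align*}
The bracket is continuous on the compact set of pmfs $r_{XY}$. It can vanish only at a product pmf in $\mathcal L$, and there is none. Hence $B_1(X;Y\|Z)>0$.

\appendices
\section{Lemmas Used in the Proof of Theorem~\ref{thm:matrix}}
\begin{proof}[Proof of Lemma~\ref{lem:queue}]
Regard $(u_k,\dots,u_{k+m-1})$ as a queue and $r_k$ as a register at time $k$. A step removes a letter $u$ from the front of the queue, appends a letter $u'$, and changes the register from $r$ to $r'$. By \eqref{eq:triangle}, the step satisfies both identities in \eqref{eq:queue} in each of the following cases:
\begin{enumerate}
\item[(a)] $r=1$ and $(u,r',u')$ is a triangle;
\item[(b)] $r'=1$ and $(r,u',u)$ is a triangle;
\item[(c)] $u=u'=1$ and $r=r'$.
\end{enumerate}
The following operations start and end with register $1$.
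\begin{itemize}
\item Step (a) with $(u,1,u)$ rotates the queue.
\item For a triangle $(u,v,w)$, step (a) with $(u,v,w)$ followed by step (b) with $(v,1,v)$ removes $u,v$ and appends $w,1$.
\item For the same triangle, step (a) with $(w,v^*,u)$ followed by step (b) with $(v^*,v,1)$ removes $w,1$ and appends $u,v$.
\end{itemize}
With the triangles $(1,v,v)$, these operations move a letter $1$ past any other letter. We may therefore view the queue as a cyclic word padded with ones. As long as there is enough padding, we can apply any defining relation of $\Gamma(\sA)$ to this word, in either direction.

The relations include $u\cdot u^*=1$. Hence two words are equal in $\Gamma(\sA)$ exactly when they are connected by finitely many such replacements and insertions or deletions of $1$. Now $\xi^*=\omega\eta^*\omega^{-1}$ in $\Gamma(\sA)$ for some word $\omega$, and the right side reduces cyclically to $\eta^*$. So, for every large $m$, the operations turn $\xi^*$ padded with ones into $(\eta^*,1,\dots,1)$.

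Start with a queue of ones and register $\xi$. Step (b) with $(\xi,\xi^*,1)$ puts $\xi^*$ in the queue and sets the register to $1$. Transform the queue into $(\eta^*,1,\dots,1)$. Step (a) with $(\eta^*,\eta,1)$ then leaves a queue of ones and register $\eta$. Steps (c) extend the sequence to any greater length.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:embed}]
The difficulty is that $\sS^{\otimes n}$ does not contain all self-adjoint matrices. Creating one off-diagonal entry also creates copies of it in other positions. The coloring lets us isolate these copies and satisfy the equations on them.

Let $\chi$ be the coloring. Regard $M_q(\sV)$ as the space of matrices of labels indexed by $[q/4]\times\{0,1\}$. Index the $n$ tensor factors by the subsets $c\subset\mathcal P$ of size one or two, and single out one factor $c_0$. An element of $\sS^{\otimes n}$ is then a matrix indexed by strings of length $n$. Every entry that we use is a label in the factor $c_0$, tensored with identity labels in the other factors. We identify such an entry with that label.

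Assign to each vertex $i$ the string $w_i$ with $w_i(c)=(\chi(i),\mathbf 1[i\in c])$. For an edge $\{i,j\}$, the strings $w_i,w_j$ differ in every coordinate. Let $\mathcal Q_{ij}$ be the set of strings that agree in each coordinate with $w_i$ or $w_j$. For $w\in\mathcal Q_{ij}$, let $\bar w$ be the string that makes the opposite choice in every coordinate. For a label $v$, the tensor
\begin{align}
\bigotimes_c\big(E_{w_i(c)w_j(c)}v_c+E_{w_j(c)w_i(c)}v_c^*\big),\qquad v_{c_0}=v,\quad v_c=1\ \ (c\ne c_0),\label{eq:edge}
\end{align}
belongs to $\sS^{\otimes n}$. Its entries lie at the positions $(w,\bar w)$ with $w\in\mathcal Q_{ij}$, and each equals $v$ or $v^*$. The entry at $(w_i,w_j)$ is $v$. The space $\sS^{\otimes n}$ also contains every diagonal matrix of self-adjoint labels.

The sets $\mathcal Q_{ij}$ have two properties.
\begin{enumerate}
\item[(i)] If $k\notin\{i,j\}$, then $w_k\notin\mathcal Q_{ij}$. This is seen in the coordinate $c=\{k\}$.
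\item[(ii)] If $\{i,j\}$ has type 2 or 3 and $\{k,k'\}$ is another edge, then $\mathcal Q_{ij}\cap\mathcal Q_{kk'}\subset\{w_i,w_j\}$. For disjoint edges, the coordinate $c=\{i,j\}$ shows that the intersection is empty. If the edges share a vertex, say $k=i$, then $\chi(k')\ne\chi(j)$, so the intersection is $\{w_i\}$.
\end{enumerate}

For each of the six matrices of the system, sum \eqref{eq:edge} over all edges, with $v$ the entry of that matrix at $(i,j)$. This defines the off-diagonal part of the corresponding hatted matrix. By (i) and (ii), the six hatted matrices have a common block diagonal form with three kinds of blocks. We choose their diagonals block by block.

\emph{The strings $w_i$.} Copy the diagonals of the given system. This block is then the given system, with the same defect.

\emph{The pairs $\{w,\bar w\}\subset\mathcal Q_{ij}\setminus\{w_i,w_j\}$ for edges of type 2 or 3.} Give $\hat a$ and $\hat b$ unit diagonals. For type 2, let $\hat f_l=\hat g_l=0$ on the block. For type 3, let $\Sigma$ be the real matrix that exchanges $w$ and $\bar w$, and write the blocks as
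\begin{align*}
\hat a=\Id+\alpha\Sigma,\qquad\hat b=\Id+\beta\Sigma,\qquad\hat f_l=(\phi\Id+\phi'\Sigma)\theta_l,\qquad\hat g_l=(\psi\Id+\psi'\Sigma)\theta_l.
\end{align*}
The real numbers $\alpha,\beta,\phi',\psi'$ are prescribed, and we are free to choose $\phi,\psi$ for each $l$. The equation $\hat f_l\hat b=\hat a\hat g_l$ holds if
\begin{align*}
\phi-\psi=\alpha\psi'-\beta\phi',\qquad\beta\phi-\alpha\psi=\psi'-\phi'.
\end{align*}
These equations have a solution because $\alpha\ne\beta$. Let $F_l,G_l$ be the real matrices that multiply $\theta_l$. They commute with each other and with $\hat a,\hat b$, so $F_1G_2\hat b=\hat aG_1G_2=F_2G_1\hat b$. Since $|\beta|<1$, we get $F_1G_2=F_2G_1$. As $\tau(\theta_1\theta_2)=\tau(\theta_2\theta_1)$, the block has defect zero.

\emph{All remaining strings.} Only edges of type 1 contribute here. Give $\hat a,\hat b$ unit diagonals and give $\hat f_l,\hat g_l$ zero diagonals. Then $\hat a=\hat b=\Id$ and $\hat f_l=\hat g_l$ on this block. The equations hold, and the defect is zero by the symmetry of $\tau$.

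The two equations in \eqref{eq:hat} now hold on every block. Moreover, $\tau^{\otimes n}(\hat f_1\hat g_2-\hat f_2\hat g_1)$ is $(q/2)^{-n}$ times the defect of the given system. Finally, every non-zero entry of $\hat a-\Id$ or $\hat b-\Id$ is an entry of $a-\Id$ or $b-\Id$, which proves the last assertion.
\end{proof}

\end{document}
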